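\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\bE{\mathbb{E}}
\def\bR{\mathbb{R}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}
\def\bP{\mathbf{P}}
\def\bK{\mathbf{K}}
\def\bG{\mathbf{G}}
\def\bM{\mathbf{M}}
\def\id{\mathrm{id}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\sech}{sech}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The de Almeida-Thouless Transition of Short Range \\ Spin Glasses on Nonamenable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nearest neighbor Gaussian Ising spin glass in a uniform field $h>0$, on an infinite regular graph with small spectral radius. In the thermodynamic limit, we bound $\bE(\langle\sigma_x\sigma_y\rangle-\langle\sigma_x\rangle\langle\sigma_y\rangle)^2$ from above and from below, for all $x,y$, by Green's functions of the simple random walk. As the degree grows, the parameters of both Green's functions tend to
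\[ \lambda=\beta^2E\sech^4(h+\beta\sqrt q Z).\]
Consequently, once the degree is large, the spin glass susceptibility is finite if $\lambda<1$ and infinite if $\lambda>1$. Thus the model has a phase transition in a field, located asymptotically on the de Almeida-Thouless line. The graph may contain arbitrarily many short cycles. Examples include all regular planar graphs of large degree and a suitable Cayley graph of every finitely generated nonamenable group.
\end{abstract}

\section{Setup and Main Results}\label{sec:intro}

Let $V$ be a countably infinite set. Let $\bP=(P_{xy})$ be a symmetric, irreducible stochastic matrix on $V$, with zero diagonal and finitely many nonzero entries in each row. The main example is $\Delta^{-1}$ times the adjacency matrix of a $\Delta$-regular graph. We write $d(x,y)$ for the distance in the graph of nonzero entries, and we set
\[ \rho=\|\bP\|_{\ell^2(V)\to\ell^2(V)},\qquad \eps=\sup_{x,y}P_{xy}^{1/2}\le \rho^{1/2}. \]
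Fix $\beta,h>0$ and let $J_{xy}=\beta P_{xy}^{1/2}g_{xy}$, where the $g_{xy}=g_{yx}$ are independent standard Gaussians. For a finite $\Lambda\subset V$ and a deterministic boundary condition $\tau\in[-1,1]^{V\setminus\Lambda}$, the Edwards-Anderson \cite{EA} Hamiltonian is
\be\label{eq:H} H_{\Lambda,\tau}(\sigma)=\sum_{\{x,y\}\cap\Lambda\neq\emptyset}J_{xy}\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x, \ee
where $\sigma_x\in\{-1,1\}$ for $x\in\Lambda$ and $\sigma_x=\tau_x$ otherwise. The choice $\tau=0$ is the free boundary condition. We denote by $\langle\cdot\rangle$ the Gibbs measure with weights $e^{H_{\Lambda,\tau}}$ and by $\bE$ the expectation over the couplings. The magnetizations and the correlation matrix are
\[ m_x=\langle\sigma_x\rangle,\qquad \bM=(m_{xy}),\qquad m_{xy}=\langle\sigma_x;\sigma_y\rangle=\langle\sigma_x\sigma_y\rangle-m_xm_y. \]
We call $\bG$ a \emph{limiting mean square correlation} if $\bG(x,y)=\lim_n\bE\,m_{xy}^2$ for all $x,y$, along some sequence $(\Lambda_n,\tau_n)$ with $\Lambda_n\uparrow V$. Every such sequence has a subsequence along which these limits exist. The spin glass susceptibility is
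\[ \chi(x)=\sum_{y\in V}\bG(x,y)\in[0,\infty]. \]

Let $E$ denote the expectation over a standard Gaussian $Z$, and put $f(Q)=E\tanh^2(h+\sqrt QZ)$. Let $q$ be the unique solution of $q=f(\beta^2q)$, and set
\be\label{eq:AT} a=E\sech^4(h+\beta\sqrt qZ),\qquad \lambda=\beta^2a. \ee
The de Almeida-Thouless (AT) line \cite{AT} is the curve $\lambda=1$.

In the Sherrington-Kirkpatrick (SK) model this curve is now known to bound the replica symmetric phase. Toninelli \cite{Ton} showed that replica symmetry fails for $\lambda>1$, and Lopatto \cite{Lop} showed that it holds for $\lambda<1$. In the latter region, Kusuoka and Nakajima \cite{KN} proved overlap concentration and identified the replicon susceptibility. Our starting point is the work of Brennecke, Xu and Yau \cite{BXY}, who proposed to detect the transition through the size of $\bM$. They proved that $\|\bM\|_{\mathrm{op}}$ is of order one for the SK model in a part of the region $\lambda<1$, after the case $h=0$ had been treated in \cite{BSXY,EAG}.

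The main question about the AT line is whether it survives when the interactions have short range. The replica method predicts that $\bG$ behaves like the Green's function $a\bK_\lambda$, where
\[ \bK_\theta=\sum_{n\ge0}\theta^n\bP^n\qquad(0\le\theta<1/\rho), \]
so that $\chi$ diverges on the AT line. On $\mathbb Z^d$, the droplet theory \cite{FH} predicts instead that no transition occurs in a field, and even the existence of a transition at $h=0$ is open (see \cite{Pei}). Rigorous results on the decay of correlations are available at sufficiently high temperature \cite{FZ}, and the transition has been analyzed on trees, where the cavity recursion is exact \cite{CCST1,CCST2}. We are not aware of a result that locates the transition in a field on infinite graphs without such a recursive structure.

In this paper we confirm the Green's function prediction, on both sides of the AT line, when $\rho$ and $\eps$ are small. The difficulty, compared to the SK model, is that $\bE\,m_{xy}^2$ is exponentially small in $d(x,y)$, whereas the errors of the cavity method do not depend on $d(x,y)$. One must show that the rare regions in which the cavity picture fails do not carry the correlations. All errors therefore have to be estimated relative to $\bE\,m_{xy}^2$ itself. The first step is a rough bound that does not see the field.

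\begin{proposition}\label{prop:rough}
If $\beta^2\rho<1$, then $\bE\,m_{xy}^2\le\bK_{\beta^2}(x,y)$ for all $\Lambda,\tau,x,y$.
\end{proposition}

\noindent\textbf{Remark 1.1.} \emph{For $\beta\ge1$ the rows of $\bK_{\beta^2}$ are not summable, so this says nothing about $\chi$. They are, however, square summable. This gap between $\ell^1$ and $\ell^2$ is what nonamenability provides, and it lets us control all error terms with crude constants. The use of a small spectral radius to obtain mean field behavior goes back to work on percolation and ferromagnets, see \cite{Sch}.}
\vspace{0.2cm}

To state the relative error bounds, let $\mu=\beta^2f'(\beta^2q)$. We check in Lemma \ref{lm:scalar} that $\mu^2<\lambda$. Set
\be\label{eq:const} L=\frac2{\mu^2+\lambda},\qquad b=1+10\beta^2(1+64\beta^2),\qquad \rho_0=\frac1{8b^2\max(1,L)}, \ee
so that $\mu^2<1/L<\lambda\le\beta^2<b$. Given $\Lambda,\tau$ and $y\in\Lambda$, define functions on $V$ by
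\be\label{eq:phi} \gamma(x)=\bE\,m_{xy}^2,\qquad \varphi=\bK_{1/L}(\gamma+\delta_y). \ee
Thus $\varphi$ is a local average of the quantity that we want to compute. The second step shows that removing a spin has a small effect on this scale. A superscript $(z)$ refers to the system from which $\sigma_z$ is removed.

\begin{proposition}\label{prop:stab}
There are $C,\eps_0>0$, depending only on $(\beta,h)$, such that if $\rho\le\rho_0$ and $\eps\le\eps_0$, then for all distinct $x,z\in\Lambda$
\[ \bE\big(m_{xy}-m_{xy}^{(z)}\big)^2\le C\eps\big(\varphi(x)+\varphi(z)\big). \]
\end{proposition}

In the third step we use estimates of this type to run the cavity method under the weight $m_{xy}^2$. This gives an approximate linear equation for $\gamma$.

\begin{proposition}\label{prop:OZ}
For every $\eta>0$ there are $r,\eps_0>0$, depending only on $(\beta,h,\eta)$, such that if $\rho\le\rho_0$, $\eps\le\eps_0$ and $d(x,V\setminus\Lambda)\ge r$, then
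\[ \big|\gamma(x)-a\,\delta_{xy}-\lambda(\bP\gamma)(x)\big|\le\eta\,\varphi(x). \]
\end{proposition}

\noindent\textbf{Remark 1.2.} \emph{The bound is uniform in $\Lambda$, $\tau$ and $d(x,y)$, and it does not require $\lambda<1$. Its proof uses neither the Parisi formula nor any result on the SK model.}
\vspace{0.2cm}

Solving this equation gives our main result.

\begin{thm}\label{thm:main}
Let $\beta,h>0$ and $\delta\in(0,1)$. There is $\eps_0=\eps_0(\beta,h,\delta)>0$ such that if $\rho\le\rho_0$ and $\eps\le\eps_0$, then every limiting mean square correlation satisfies
\[ (1-\delta)\,a\,\bK_{(1-\delta)\lambda}(x,y)\le\bG(x,y)\le(1+\delta)\,a\,\bK_{(1+\delta)\lambda}(x,y)\qquad\text{for all }x,y\in V. \]
\end{thm}

\begin{proof}
Inequalities between matrices are meant entrywise. By Prop.\ \ref{prop:rough}, all matrix products below converge, and dominated convergence applies to $\varphi$ as $\Lambda_n\uparrow V$. Hence Prop.\ \ref{prop:OZ} gives
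\be\label{eq:OZlim} |\bG-a\,\id-\lambda\bP\bG|\le\eta\,\bK_{1/L}(\bG+\id). \ee
Put $\theta_\pm=(1\pm\delta/2)\lambda$. Decreasing $\delta$, we may assume $\theta_->1/L$. For $\theta\in\{\theta_-,\theta_+\}$ we have
\[ \theta\bK_\theta\bP=\bK_\theta-\id,\qquad \bK_\theta\bK_{1/L}\le C_\delta\bK_\theta,\qquad\text{where }C_\delta=\Big(1-\frac1{\theta_-L}\Big)^{-1}. \]
Choose $\eta=\delta a/(3C_\delta)$ and multiply \eqref{eq:OZlim} from the left by $\bK_\theta$. This yields
\[ \Big|\frac\lambda\theta\,\bG-a\bK_\theta+\Big(1-\frac\lambda\theta\Big)\bK_\theta\bG\Big|\le\frac{\delta a}3\,\big(\bK_\theta\bG+\bK_\theta\big). \]
Now $a\le1$, $1-\lambda/\theta_+\ge\delta/3$ and $\lambda/\theta_--1\ge\delta/3$. The terms with $\bK_\theta\bG$ therefore have a favorable sign in both cases, and we obtain
\[ (1-\delta/2)(1-\delta/3)\,a\bK_{\theta_-}\le\bG\le(1+\delta/2)(1+\delta/3)\,a\bK_{\theta_+}. \qedhere \]
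\end{proof}

The matrix $\bP^n$ is stochastic and its entries vanish when $d(x,y)>n$. Summing over $y$ thus gives the phase transition.

\begin{corollary}\label{cor:AT}
Let $\lambda\neq1$ and $\rho\le\rho_0$, and let $\eps$ be small enough, depending on $(\beta,h)$. Then the following holds for every limiting mean square correlation and every $x\in V$.
\begin{enumerate}
\item[1)] If $\lambda<1$, then $\chi(x)<\infty$, and $\sum_{y:\,d(x,y)\ge n}\bG(x,y)$ decays exponentially in $n$. Moreover, $\chi(x)\to a/(1-\lambda)$ uniformly as $\eps\to0$.
\item[2)] If $\lambda>1$, then $\chi(x)=\infty$, and $\sum_{y:\,d(x,y)\le n}\bG(x,y)$ grows at least exponentially in $n$.
\end{enumerate}
\end{corollary}

\noindent\textbf{Remark 1.3.} \emph{Since $\eps\le\rho^{1/2}$, both hypotheses hold as soon as $\rho$ is small enough. Here are three examples.}
\begin{enumerate}
\item[(i)] \emph{Every infinite $\Delta$-regular planar graph, such as a regular hyperbolic tessellation, has $\rho\le2\sqrt{3/\Delta}$. Indeed, its finite subgraphs can be oriented with out-degrees at most three, and the Schur test applies.}
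\item[(ii)] \emph{Every finitely generated nonamenable group has Cayley graphs with arbitrarily small $\rho$, by a theorem of Thom \cite{Thom}.}
\item[(iii)] \emph{Given a regular graph with $\rho\le\rho_0$, replace each vertex by $n$ copies and each edge by a complete bipartite graph. This leaves $\rho$ unchanged and sends $\eps\to0$ as $n\to\infty$. The resulting graphs are far from locally tree-like.}
\end{enumerate}

\noindent\textbf{Remark 1.4.} \emph{The method does not reach $\mathbb Z^d$ or finite graphs, where $\rho=1$. On a fixed graph it leaves a neighborhood of the AT line undecided. The transition that we prove is the divergence of $\chi$, and we make no claim about replica symmetry breaking for $\lambda>1$.}
\vspace{0.2cm}

Section \ref{sec:corr} proves Prop.\ \ref{prop:rough} and bounds products of two point functions, as well as three point functions, in terms of a bootstrap constant. Section \ref{sec:stab} closes the bootstrap and proves Prop.\ \ref{prop:stab}. Bootstrapping with diagrammatic error terms is an idea borrowed from the lace expansion \cite{HS}. Section \ref{sec:OZ} proves Prop.\ \ref{prop:OZ} by the cavity method, in the spirit of \cite[Chapter 1]{Tal}.

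\section{Bounds on Two and Three Point Functions}\label{sec:corr}

We call a pair $S=(\Lambda,\tau)$ a \emph{system}. The sites in $\Lambda(S)=\Lambda$ are \emph{free} and the others are \emph{frozen}. We write $\partial_w$ for the derivative with respect to the external field at $w$, and $m_{xwy}=\partial_wm_{xy}$. The cumulants $m_{xy}$ and $m_{xwy}$ vanish if one of their sites is frozen.

For $z\in\Lambda(S)$ and $s\in[-1,1]$, let $S^{z,s}$ be the system in which $z$ is frozen at the value $s$. If $z$ is already frozen, set $S^{z,s}=S$. We use the same superscript for quantities computed in $S^{z,s}$. Thus $s=\pm1$ amounts to conditioning on $\sigma_z=\pm1$, and $s=0$ to removing $\sigma_z$. As in \cite{ABSY,BXY}, we work with the differences
\[ i_x(w)=\tfrac12\big(m_w^{x,+}-m_w^{x,-}\big),\qquad\text{which satisfy}\qquad m_{xw}=(1-m_x^2)\,i_x(w). \]
Note that $i_x(x)=1$ if $x$ is free, and that $i_x(w)=0$ if $x$ or $w$ is frozen.

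Let $x$ be free, let $g^x=(g_{xz})_{z\in\Lambda(S)}$, and let $\bE_x$ be the expectation over $g^x$. Let $F$ be $m_w$ with $w\ne x$, a cumulant, or the logarithm of the partition function. Then $F^{x,s}$ is obtained from $F^{x,0}$ by adding the field $sJ_{xz}$ at each free site $z$. Hence $\frac12(F^{x,+}-F^{x,-})$ is an \emph{odd} function of $g^x$, and its derivative in $g_{xz}$ is $\frac12\beta P_{xz}^{1/2}(\partial_zF^{x,+}+\partial_zF^{x,-})$. Odd functions have mean zero, so the Gaussian Poincar\'e inequality gives
\begin{align}
\bE_x\Big(\frac{F^{x,+}-F^{x,-}}2\Big)^2&\le\frac{\beta^2}2\sum_{z,\pm}P_{xz}\,\bE_x\big(\partial_zF^{x,\pm}\big)^2, \label{eq:P1}\\
\bE_x\Big(\frac{F^{x,+}-F^{x,-}}2-\sum_zJ_{xz}\,\partial_zF^{x,0}\Big)^2&\le\frac{\beta^2}2\sum_{z,\pm}P_{xz}\,\bE_x\big(\partial_zF^{x,\pm}-\partial_zF^{x,0}\big)^2, \label{eq:P2}
\end{align}
where $z$ runs over the free sites.

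\begin{proof}[Proof of Prop.\ \ref{prop:rough}]
We use induction on $|\Lambda|$. The claim is trivial if $x$ is frozen or $x=y$. Otherwise, \eqref{eq:P1} with $F=m_y$ and the induction hypothesis give
\[ \bE\,m_{xy}^2\le\bE\,i_x(y)^2\le\beta^2(\bP\bK_{\beta^2})(x,y)=\bK_{\beta^2}(x,y). \qedhere \]
\end{proof}

From now on we assume $\rho\le\rho_0$, and $C$ denotes constants that depend only on $(\beta,h)$. We fix a system $S_0=(\Lambda_0,\tau_0)$ and a site $y\in\Lambda_0$, and we define $\gamma$ and $\varphi$ by \eqref{eq:phi} for this system. Then
\be\label{eq:harnack} \varphi>0,\qquad \gamma+\delta_y\le\varphi,\qquad \bP\varphi\le L\varphi. \ee
For a finite set $B$ we write $\varphi(B)=\sum_{x\in B}\varphi(x)$. In matrix products, $\varphi$ stands for the corresponding diagonal matrix.

Let $\cS$ be the class of systems $S$ obtained from $S_0$ by freezing a set $A(S)\subset\Lambda_0$ at arbitrary values in $[-1,1]$. We abbreviate $I_x=i_x(y)$, and we let $\Gamma$ be the smallest number in $[1,\infty)$ such that
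\be\label{eq:Gamma} \bE\,I_x(S)^2\le\Gamma\,2^{|A(S)|}\,\varphi\big(A(S)\cup\{x\}\big)\qquad\text{for all }S\in\cS,\ x\in V. \ee
Such a number exists because $|I_x|\le1$ and $\Lambda_0$ is finite. We show in Section \ref{sec:stab} that $\Gamma\le C$.

The small factors in our estimates come from the following bounds, valid for $z\neq w$:
\be\label{eq:diagram} \bK_{2b}(z,w)\le C\eps,\qquad(\bK_{2b}\,\varphi\,\bK_{2b})(z,w)\le C\eps\,\varphi(\{z,w\}). \ee
To see this, note that $\|\bP\delta_w\|_2\le\eps$, so that $\bP^k(u,w)\le\eps\rho^{k-1}$ for $k\ge1$. This gives the first bound. For $k\ge\max(j,1)$, it gives together with \eqref{eq:harnack} that
\[ (2b)^{j+k}(\bP^j\varphi\bP^k)(z,w)\le\big(4b^2\max(1,L)\big)^k\eps\rho^{k-1}\varphi(z)\le C\eps\,2^{-k}\varphi(z). \]
The terms with $j>k$ are symmetric, and the term $j=k=0$ vanishes. The same computation shows that the diagonal entries are finite.

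We need a weighted version of the Poincar\'e inequality. Its proof is the rotation argument of Maurey and Pisier \cite{Pis}.

\begin{lemma}\label{lm:rot}
Let $g,g'$ be independent standard Gaussian vectors and $g_\alpha=g\cos\alpha+g'\sin\alpha$. If $X$ and $I$ are smooth and bounded, with bounded gradients, and $X$ is odd, then
\[ \bE\,X(g)^2I(g)^2\le\frac{10}\pi\int_0^\pi\bE\,|\nabla X(g_\alpha)|^2\big(I(g)^2+|\nabla I(g)|^2\big)\,d\alpha. \]
\end{lemma}

\begin{proof}
The derivative $\dot g_\alpha$ is a standard Gaussian vector independent of $g_\alpha$, and $g=g_\alpha\cos\alpha-\dot g_\alpha\sin\alpha$. Since $2X(g)=X(g_0)-X(g_\pi)$, we have
\[ X(g)^2\le\frac\pi4\int_0^\pi\big(\nabla X(g_\alpha)\cdot\dot g_\alpha\big)^2d\alpha. \]
For a function $k$ of one variable, integration by parts gives $EZ^2k(Z)^2=Ek(Z)^2+2EZk(Z)k'(Z)$, and hence $EZ^2k(Z)^2\le2Ek(Z)^2+4Ek'(Z)^2$. Apply this, given $g_\alpha$, to the component of $\dot g_\alpha$ in the direction $\nabla X(g_\alpha)$, and use $\pi^2<10$.
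\end{proof}

The next lemma is the main decoupling estimate. It shows that distinct spins remain weakly correlated when the disorder is weighted by $I_x^2$, however small this weight is.

\begin{lemma}\label{lm:two}
Let $S,S'\in\cS$ and $A'=A(S')$. For all $x$ and all $z\ne w$,
\[ \bE\,i_z(w;S)^2I_x(S')^2\le C\eps\,\Gamma\,2^{|A'|}\,\varphi\big(A'\cup\{x,z,w\}\big). \]
\end{lemma}

\begin{proof}
For the induction, we allow $S$ and $S'$ to be built from two different families of couplings, each with the original law. We only require that the couplings on the edges inside $\Lambda(S)$ are common to both families and independent of all other couplings in both families. With $\Theta=(1+L)\bK_b\varphi\bK_b$, we claim that for all $x,z,w$
\be\label{eq:two} \bE\,i_z(w;S)^2I_x(S')^2\le\Gamma\,2^{|A'|}\Big(\bK_b(z,w)\,\varphi(A'\cup\{x\})+\Theta(z,w)\Big). \ee
By \eqref{eq:diagram}, this implies the lemma.

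We prove \eqref{eq:two} by induction on $|\Lambda(S)|$. The l.h.s.\ vanishes if $z$ is frozen in $S$ or $x$ is frozen in $S'$. For $z=w$, the claim follows from \eqref{eq:Gamma}. In the remaining case we apply Lemma \ref{lm:rot} in the variables $g^z=(g_{zt})_{t\in\Lambda(S)}$, with $X=i_z(w;S)$ and $I=I_x(S')$. As in \eqref{eq:P1},
\be\label{eq:gradX} |\nabla X|^2\le\frac{\beta^2}2\sum_{v,\pm}P_{zv}\,i_v(w;S^{z,\pm})^2. \ee
To bound $\nabla I$, observe that in any system $T$
\be\label{eq:edge} |\langle\sigma_z\sigma_t;\sigma_y\rangle|\le\sum_\pm|I_z(T^{t,\pm})|+\sum_\pm|I_t(T^{z,\pm})|. \ee
Indeed, the l.h.s.\ is at most half the oscillation of the conditional expectation of $\sigma_y$ given $(\sigma_z,\sigma_t)$, and we can change these two spins one at a time. The derivative of $I$ in $J_{zt}$ is half the difference of $\langle\sigma_z\sigma_t;\sigma_y\rangle$ in the two systems $(S')^{x,\pm}$. By \eqref{eq:edge} and Cauchy-Schwarz,
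\be\label{eq:gradI} |\nabla I|^2\le2\beta^2\sum_{t\in\Lambda(S)}P_{zt}\sum_{(u,\widetilde S)}I_u(\widetilde S)^2. \ee
Here the inner sum has eight terms, each with $\widetilde S\in\cS$, $|A(\widetilde S)|\le|A'|+2$ and $A(\widetilde S)\cup\{u\}\subset A'\cup\{x,z,t\}$.

In Lemma \ref{lm:rot}, the r.h.s.\ of \eqref{eq:gradX} is evaluated with $g^z$ replaced by its rotated copy. This preserves the law of the first family of couplings, and it does not affect the edges inside $\Lambda(S)\setminus\{z\}$. The induction hypothesis therefore applies to the pairs $(S^{z,\pm},S')$ and $(S^{z,\pm},\widetilde S)$. Using $\sum_tP_{zt}\varphi(t)\le L\varphi(z)$ and $10\beta^2(1+64\beta^2)\le b$, we bound the l.h.s.\ of \eqref{eq:two} by
\[ \Gamma\,2^{|A'|}\Big((b\bP\bK_b)(z,w)\big[\varphi(A'\cup\{x\})+(1+L)\varphi(z)\big]+(b\bP\Theta)(z,w)\Big). \]
This proves \eqref{eq:two}, because $b\bP\bK_b\le\bK_b$ and $\Theta=(1+L)\varphi\bK_b+b\bP\Theta$.
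\end{proof}

\begin{lemma}\label{lm:three}
Let $S\in\cS$ and $A=A(S)$. For all $z\neq w$,
\[ \bE\,m_{zwy}(S)^2\le C\eps\,\Gamma\,2^{|A|}\,\varphi\big(A\cup\{z,w\}\big). \]
\end{lemma}

\begin{proof}
Set $\Theta'=8\bK_b(\varphi\bK_b^2+\Theta)$. We show by induction on $|\Lambda(S)|$ that for all $z,w$
\be\label{eq:three} \bE\,m_{zwy}(S)^2\le\Gamma\,2^{|A|}\Big(8\bK_b^2(z,w)\,\varphi(A)+\Theta'(z,w)\Big). \ee
Since $\bK_b^2\le\bK_{2b}$, the lemma then follows from \eqref{eq:diagram}.

We may assume that $z$ is free. Differentiating $m_{zy}=(1-m_z^2)I_z$ gives
\[ m_{zwy}=(1-m_z^2)\,\frac{m_{wy}^{z,+}-m_{wy}^{z,-}}2-2m_zm_{zw}I_z. \]
By \eqref{eq:P1} with $F=m_{wy}$,
\[ \bE\,m_{zwy}^2\le\beta^2\sum_{v,\pm}P_{zv}\,\bE\big(m_{vwy}^{z,\pm}\big)^2+8\,\bE\,i_z(w)^2I_z^2. \]
We insert the induction hypothesis and \eqref{eq:two}, and use $4\beta^2\le b$. This bounds the r.h.s.\ by
\[ \Gamma\,2^{|A|}\Big(8(b\bP\bK_b^2+\bK_b)(z,w)\big[\varphi(A)+\varphi(z)\big]+(b\bP\Theta'+8\Theta)(z,w)\Big). \]
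As $b\bP\bK_b^2+\bK_b=\bK_b^2$ and $\Theta'=8\varphi\bK_b^2+8\Theta+b\bP\Theta'$, this equals the r.h.s.\ of \eqref{eq:three}.
\end{proof}

\section{Proof of Proposition \ref{prop:stab}}\label{sec:stab}

We first estimate the effect of freezing one spin, in terms of $\Gamma$. The interpolation in the variance of the couplings at one site follows \cite{ABSY,BXY}.

\begin{lemma}\label{lm:freeze}
Let $S\in\cS$, $A=A(S)$ and $s\in[-1,1]$, and let $x,z\in\Lambda(S)$ be distinct. Then
\be\label{eq:freezeD} \bE\big(m_{xy}^{z,s}-m_{xy}\big)^2\le C\eps\,\Gamma\,2^{|A|}\,\varphi\big(A\cup\{x,z\}\big). \ee
If moreover $S'\in\cS$, $A'=A(S')$, and $I_u(S')$ does not depend on $g^z$, then
\be\label{eq:freezem} \bE\,I_u(S')^2\big(m_x^{z,s}-m_x\big)^2\le C\eps\,\Gamma\,2^{|A'|}\,\varphi\big(A'\cup\{u,x,z\}\big). \ee
\end{lemma}

\begin{proof}
We first compare $S^{z,s}$ with $S^{z,0}$. For $F=m_x$ or $F=m_{xy}$, integration by parts gives
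\[ \frac d{dt}\,\bE_zF^{z,\sqrt t}=\frac{\beta^2}2\sum_wP_{zw}\,\bE_z\,\partial_w^2F^{z,\sqrt t}. \]
We split $F^{z,s}-F^{z,0}$ into its fluctuation and its mean under $\bE_z$. The Poincar\'e inequality and Jensen's inequality then yield
\be\label{eq:heat} \bE_z\big(F^{z,s}-F^{z,0}\big)^2\le C\sum_wP_{zw}\Big(\bE_z\big(\partial_wF^{z,s}\big)^2+\int_0^1\bE_z\big(\partial_w^2F^{z,\sqrt t}\big)^2dt\Big). \ee
The derivatives that appear are
\[ \partial_wm_x=m_{xw},\qquad\partial_w^2m_x=-2m_wm_{xw}, \]
\[ \partial_wm_{xy}=m_{xwy},\qquad\partial_w^2m_{xy}=-2m_wm_{xwy}-2m_{wy}m_{xw}. \]
For $F=m_x$, we multiply \eqref{eq:heat} by $I_u(S')^2$ before taking the expectation. For both choices of $F$, the terms with $w\ne x$ are bounded by Lemmas \ref{lm:two} and \ref{lm:three}, and they are summed with $\bP\varphi\le L\varphi$. The term $w=x$ carries the factor $P_{zx}\le\eps^2$. It is bounded by \eqref{eq:Gamma}, since $m_{xxy}=-2m_xm_{xy}$. This proves \eqref{eq:freezeD} and \eqref{eq:freezem} with $m_{xy}^{z,0}$ and $m_x^{z,0}$ in place of $m_{xy}$ and $m_x$.

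To pass to $S$ itself, we condition on $\sigma_z$. With $p_\pm=(1\pm m_z)/2$,
\[ m_x=\sum_\pm p_\pm m_x^{z,\pm},\qquad m_{xy}=\sum_\pm p_\pm m_{xy}^{z,\pm}+(1-m_z^2)\,i_z(x)I_z. \]
The last term is bounded by Lemma \ref{lm:two}, and the claims follow from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Prop.\ \ref{prop:stab}]
By \eqref{eq:freezeD} with $S=S_0$ and $s=0$, it suffices to show that $\Gamma\le C$ for small $\eps$. Let $S\in\cS$, $A=A(S)$, $k=|A|$ and $x\in\Lambda(S)$. If $x=y$, then $I_x^2=1\le\varphi(x)$. Otherwise \eqref{eq:P1} gives
\[ \bE\,I_x(S)^2\le\frac{\beta^2}2\sum_{w,\pm}P_{xw}\,\bE\,m_{wy}(S^{x,\pm})^2. \]
The system $S^{x,\pm}$ is obtained from $S_0$ by freezing $k+1$ spins, one after the other. For $w\in\Lambda(S)\setminus\{x\}$, we apply \eqref{eq:freezeD} at each of these steps and get
\[ \big(\bE\,m_{wy}(S^{x,\pm})^2\big)^{1/2}\le\varphi(w)^{1/2}+\sum_{j=0}^k\Big(C\eps\,\Gamma\,2^j\varphi\big(A\cup\{x,w\}\big)\Big)^{1/2}. \]
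Together with \eqref{eq:harnack}, this shows that
\[ \bE\,I_x(S)^2\le2\beta^2L\,\varphi(x)+C\eps\,\Gamma\,2^k\varphi(A\cup\{x\}). \]
By the minimality of $\Gamma$, we have $\Gamma\le1+2\beta^2L+C\eps\Gamma$. Since $\Gamma$ is finite, it follows that $\Gamma\le C$ when $\eps$ is small.
\end{proof}

\section{Proof of Proposition \ref{prop:OZ}}\label{sec:OZ}

We begin with some facts about the replica symmetric recursion. For $R\in[0,1]^V$, set
\[ (\Phi R)_z=\sum_wP_{zw}f(\beta^2R_w). \]
We also write $\psi=\tanh\cdot\sech^2$, so that $f'(Q)=E\psi'(h+\sqrt QZ)$. The functions $f$, $f'$ and $\bar a(Q)=E\sech^4(h+\sqrt QZ)$ are Lipschitz on $[0,\infty)$. The upper bound in \eqref{eq:LG} below is the Lata{\l}a-Guerra lemma (see \cite{Tal}).

\begin{lemma}\label{lm:scalar}
We have $\mu^2<\lambda$. Moreover, $|(\Phi^nR)_z-q|\to0$ as $n\to\infty$, uniformly in $R$, $z$ and $\bP$.
\end{lemma}

\begin{proof}
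With $Y=h+\sqrt QZ$, we have $Qf'(Q)=E(Y-h)\psi(Y)$. At $Q=\beta^2q$, Cauchy-Schwarz gives
\[ \mu^2\le\frac{\beta^2}q\,E\tanh^2(Y)\sech^4(Y)<\frac{\beta^2}q\,qa=\lambda. \]
The strict inequality holds because $\tanh^2Y$ is increasing and $\sech^4Y$ is decreasing in $|Y|$.

Next, we claim that
\be\label{eq:LG} -\tfrac12\le Qf'(Q)/f(Q)<1\qquad\text{for all }Q>0. \ee
The upper bound holds because $t\psi(t)<\tanh^2t$ for $t\ne0$, while $E\psi(Y)\ge0$ since $\psi$ is odd and positive on $(0,\infty)$. The lower bound holds because $\sqrt{2\pi Q}\,f(Q)=\int\tanh^2(t)\,e^{-(t-h)^2/2Q}dt$ is increasing in $Q$.

Let $q_0=\min_{[0,\beta^2]}f>0$. By \eqref{eq:LG}, the map $t\mapsto f(\beta^2t)$ is a strict contraction of $[q_0,1]$ for the metric $|\log t-\log t'|$. The entries of $\Phi R$ lie in $[q_0,1]$, and averaging with $\bP$ preserves intervals. This proves the second claim.
\end{proof}

In the rest of this section, $\eps$ is so small that $\Gamma\le C$. Quantities without superscript refer to $S_0$, and the superscript $(w)$ refers to $S_0^{w,0}$. We use the notation
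\[ R_z=\sum_tP_{zt}m_t^2,\qquad U_z=\sum_tP_{zt}m_tm_{ty},\qquad W_u=m_{uy}^2+\delta_{uy}. \]
Thus $R_z$ is the local overlap, and $W_u$ is the weight under which we have to control it. We write $o(1)$ for a quantity that is smaller than any given $\eta>0$, provided that $\eps\le\eps_0$ and the site under consideration is at distance at least $r$ from $V\setminus\Lambda_0$, for suitable $\eps_0,r$ depending only on $(\beta,h,\eta)$. Sums of $\varphi$ against powers of $\bP$ are always bounded by \eqref{eq:harnack}.

We have $\bE W_u\le\varphi(u)$ and $\bE W_u^{(w)}\le C\varphi(\{u,w\})$. Moreover, $W_u^{(w)}\le I_u(S_0^{w,0})^2+\delta_{uy}I_y(S_0)^2$, and both terms are independent of $g^w$, the second because $I_y(S_0)=1$. Lemma \ref{lm:freeze} and Cauchy-Schwarz therefore give, for free sites $t\neq w$ and every $u$,
\be\label{eq:basic}\begin{split}
\bE\big|W_t-W_t^{(w)}\big|&\le C\eps^{1/2}\varphi(\{t,w\}),\\
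\bE\,W_u^{(w)}\big|m_t-m_t^{(w)}\big|&\le C\eps^{1/2}\varphi(\{u,t,w\}),\\
\bE\big(m_tm_{ty}-m_t^{(w)}m_{ty}^{(w)}\big)^2&\le C\eps\,\varphi(\{t,w\}).
\end{split}\ee
In the sums defining $R_z$ and $U_z$, the term $t=w$ has weight $P_{zw}\le\eps^2$. Hence, for all $z$ and $u$,
\be\label{eq:basicR} \bE\,W_u^{(w)}\big|R_z-R_z^{(w)}\big|\le C\eps^{1/2}\varphi(\{u,z,w\}),\qquad\bE\big(U_z-U_z^{(w)}\big)^2\le C\eps\,\varphi(\{z,w\}). \ee

For a site $w\in\Lambda_0$ whose neighbors all lie in $\Lambda_0$, we introduce the cavity fields
\[ Y_w=h+\sum_tJ_{wt}m_t^{(w)},\qquad X_w=\delta_{wy}+\sum_tJ_{wt}m_{ty}^{(w)}. \]
Under $\bE_w$ they are jointly Gaussian. The variance of $Y_w$ is $\beta^2R_w^{(w)}$, and the covariance of $X_w$ and $Y_w$ is $\beta^2U_w^{(w)}$. Note that $X_y=1$, because $m_{ty}^{(y)}=0$ for all $t$. We also set
\be\label{eq:Wbar} \overline W_w=\bE_wX_w^2=\delta_{wy}+\beta^2\sum_tP_{wt}\big(m_{ty}^{(w)}\big)^2\le W_w^{(w)}+\beta^2\sum_tP_{wt}W_t^{(w)}, \ee
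so that $\bE\overline W_w\le C\varphi(w)$.

\begin{lemma}\label{lm:cavity}
For such $w$, every $u$, and $k(t)=1-t^2$ or $k(t)=t(1-t^2)$,
\begin{align}
\bE\,W_u^{(w)}(m_w-\tanh Y_w)^2&\le C\eps\,\varphi(\{u,w\}),\label{eq:cavm}\\
\bE\big(k(m_w)I_w-k(\tanh Y_w)X_w\big)^2&\le C\eps^{1/2}\varphi(w).\label{eq:cavD}
\end{align}
\end{lemma}

\begin{proof}
If $F$ is the logarithm of the partition function, then $m_w=\tanh\big(h+\frac12(F^{w,+}-F^{w,-})\big)$. Thus \eqref{eq:cavm} follows from \eqref{eq:P2} and \eqref{eq:freezem}. Likewise, \eqref{eq:P2} with $F=m_y$ and \eqref{eq:freezeD} give $\bE(I_w-X_w)^2\le C\eps\varphi(w)$ for $w\ne y$, while $I_y=X_y=1$.

Since $k$ is bounded and Lipschitz on $[-1,1]$, it remains to estimate $\bE X_w^2\Delta_w^2$ for $\Delta_w=m_w-\tanh Y_w$. We have $\bE_wX_w^4\le3\overline W_w^2$ and $|\Delta_w|\le2$. Two applications of Cauchy-Schwarz give
\[ \bE X_w^2\Delta_w^2\le C\,\bE\,\overline W_w(\bE_w\Delta_w^2)^{1/2}\le C\big(\bE\overline W_w\big)^{1/2}\big(\bE\overline W_w\Delta_w^2\big)^{1/2}. \]
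By \eqref{eq:Wbar} and \eqref{eq:cavm}, this is at most $C\eps^{1/2}\varphi(w)$.
\end{proof}

The next lemma shows that the correlations are not carried by regions with an atypical overlap.

\begin{lemma}\label{lm:overlap}
We have $\bE\,\overline W_z\big|R_z^{(z)}-q\big|\le o(1)\varphi(z)$.
\end{lemma}

\begin{proof}
Put $\xi_w=m_w^2-f(\beta^2R_w)$, so that $|\xi_w|\le1$. For every $u$,
\be\label{eq:LLN} \bE\,W_u\big(R_z-(\Phi R)_z\big)^2=\sum_{w,w'}P_{zw}P_{zw'}\,\bE\,W_u\xi_w\xi_{w'}. \ee
The terms with $w\in\{u,w'\}$ contribute at most $2\eps^2\varphi(u)$. In each of the other terms we replace, in this order,
\[ W_u\ \text{ by }\ W_u^{(w)},\qquad\xi_{w'}\ \text{ by }\ \xi_{w'}^{(w)},\qquad\xi_w\ \text{ by }\ \widetilde\xi_w=\tanh^2Y_w-f\big(\beta^2R_w^{(w)}\big). \]
By \eqref{eq:basic}, \eqref{eq:basicR} and \eqref{eq:cavm}, the error is at most $C\eps^{1/2}\varphi(\{u,w,w'\})$. The resulting expectation vanishes, since $\bE_w\widetilde\xi_w=0$ and the other two factors do not depend on $g^w$. Hence \eqref{eq:LLN} is at most $C\eps^{1/2}\varphi(\{u,z\})$, and Cauchy-Schwarz gives
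\[ \bE\,W_u\big|R_z-(\Phi R)_z\big|\le C\eps^{1/4}\varphi(\{u,z\}). \]

Since $f$ is Lipschitz, $|R-\Phi^nR|\le\sum_{j<n}(C\bP)^j|R-\Phi R|$ pointwise. We choose $n$ large by Lemma \ref{lm:scalar}, and then $r$ large and $\eps$ small. This gives
\[ \bE\,W_u|R_z-q|\le o(1)\varphi(\{u,z\}). \]
By \eqref{eq:basic} and \eqref{eq:basicR}, the same bound holds for $\bE\,W_u^{(z)}|R_z^{(z)}-q|$. For $u=z$ we use here that $W_z^{(z)}\le W_z$. The claim now follows from \eqref{eq:Wbar}.
\end{proof}

Finally, we show that the response of the local overlap to the field at $y$, which equals $2U_z$, is negligible. This is where we need $\mu^2L<1$.

\begin{lemma}\label{lm:long}
We have $\bE\,U_z^2\le o(1)\varphi(z)$.
\end{lemma}

\begin{proof}
Put $\zeta_w=m_wm_{wy}-\mu U_w$, so that $\bE\zeta_w^2\le C\varphi(w)$ and
\be\label{eq:LLN2} \bE\big(U_z-\mu(\bP U)_z\big)^2=\sum_{w,w'}P_{zw}P_{zw'}\,\bE\,\zeta_w\zeta_{w'}. \ee
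The terms with $w=w'$ contribute at most $C\eps^2\varphi(z)$. For $w\ne w'$ we replace
\[ \zeta_{w'}\ \text{ by }\ \zeta_{w'}^{(w)},\qquad\zeta_w\ \text{ by }\ \widetilde\zeta_w=\psi(Y_w)X_w-\mu U_w^{(w)}. \]
By \eqref{eq:basic}, \eqref{eq:basicR}, \eqref{eq:cavD} and Cauchy-Schwarz, the error is at most $C\eps^{1/4}\varphi(\{w,w'\})$. If $w=y$, then $\zeta_{w'}^{(w)}=0$. If $w\ne y$, Gaussian integration by parts gives
\[ \bE_w\widetilde\zeta_w=\beta^2\Big(f'\big(\beta^2R_w^{(w)}\big)-f'(\beta^2q)\Big)U_w^{(w)}. \]
Since $\beta^2(U_w^{(w)})^2\le\overline W_w$, Lemma \ref{lm:overlap} shows that $\bE(\bE_w\widetilde\zeta_w)^2\le o(1)\varphi(w)$. As $\zeta_{w'}^{(w)}$ does not depend on $g^w$, we conclude that \eqref{eq:LLN2} is at most $o(1)\varphi(z)$.

Now write
\[ U=\mu^n\bP^nU+\sum_{j<n}\mu^j\bP^j(U-\mu\bP U). \]
By Jensen's inequality, $\bE(\mu^n\bP^nU)_z^2\le\mu^{2n}(\bP^{n+1}\gamma)(z)\le L(\mu^2L)^n\varphi(z)$. For fixed $n$, the second moment of the sum over $j$ is at most $o(1)\varphi(z)$. Since $\mu^2L<1$, the lemma follows by taking $n$ large.
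\end{proof}

\begin{proof}[Proof of Prop.\ \ref{prop:OZ}]
Recall that $m_{xy}=(1-m_x^2)I_x$. By \eqref{eq:cavD} and Cauchy-Schwarz,
\[ \big|\gamma(x)-\bE\sech^4(Y_x)X_x^2\big|\le C\eps^{1/4}\varphi(x). \]
Integrating by parts twice, we find
\[ \bE_x\sech^4(Y_x)X_x^2=\bar a\big(\beta^2R_x^{(x)}\big)\,\overline W_x+\beta^4\big(U_x^{(x)}\big)^2\,\bE_x(\sech^4)''(Y_x). \]
This also holds for $x=y$, where $X_x=1$ and $U_x^{(x)}=0$. By Lemma \ref{lm:long} and \eqref{eq:basicR}, the expectation of the second term is at most $o(1)\varphi(x)$ in absolute value. By Lemma \ref{lm:overlap}, the expectation of the first term differs from $a\,\bE\overline W_x$ by at most $o(1)\varphi(x)$. Finally, \eqref{eq:Wbar} and \eqref{eq:basic} give
\[ \big|\bE\overline W_x-\delta_{xy}-\beta^2(\bP\gamma)(x)\big|\le C\eps^{1/2}\varphi(x). \]
Since $\lambda=\beta^2a$, this proves the proposition.
\end{proof}

\end{document}
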